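\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\nf}{\operatorname{nf}}
\newcommand{\sig}{\operatorname{sig}}
\newcommand{\Min}{\operatorname{Min}}

\begin{document}

\title{Conjugacy growth for acylindrically hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Conjugacy classes are the group theoretic counterpart of closed geodesics, and we first recall how they are counted. Let $G$ be an infinite group with a finite symmetric generating set $S$. Write $|g|$ for the word length of $g$, $d$ for the word metric and $s_n$ for the number of elements of length $n$.

\begin{definition}
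The {\it growth rate} of $(G,S)$ is $h=\lim_{n\to\infty}\frac1n\log s_n$. The {\it length} of the conjugacy class of $g$ is $\ell(g)=\min_{x\in G}|x^{-1}gx|$. We write $\Pi(n)$ for the number of conjugacy classes of length $n$.
\end{definition}

An element $g$ of infinite order is {\it primitive} if $g^k\ne f^m$ for all $f\in G$ and $0<k<m$. Two elements are {\it commensurate} if they have conjugate non-zero powers. Let $\phi_{cj}(n)$, $\phi_{pc}(n)$ and $\phi_{cm}(n)$ be the numbers of conjugacy classes, primitive conjugacy classes and commensurability classes which meet the ball of radius $n$.

On a closed negatively curved manifold of entropy $h$, the number of closed geodesics of length at most $R$ is asymptotic to $e^{hR}/hR$, by a theorem of Margulis \cite{margulis}. For non-elementary hyperbolic groups, Coornaert and Knieper \cite{ck1,ck2} and Antol\'in and Ciobanu \cite{ac} showed that each of the three functions above satisfies
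\begin{equation}\label{order}
C^{-1}\frac{e^{hn}}n\le\phi(n)\le C\frac{e^{hn}}n
\end{equation}
for some $C>0$ and all large $n$. Antol\'in and Ciobanu deduced that the series $\sum_n\phi(n)z^n$ are transcendental, which settled a conjecture of Rivin \cite{rivin}. They then proposed the following extension.

\medskip\noindent
{\bf Strengthened Rivin Conjecture} \cite{ac}. {\it For a finitely generated acylindrically hyperbolic group, the generating series of $\phi_{cj}$, $\phi_{pc}$ and $\phi_{cm}$ are transcendental.}
\medskip

Gekhtman and Yang \cite{gy} obtained (\ref{order}) for $\phi_{cj}$ and $\phi_{pc}$ when the Cayley graph has a strongly contracting element, which covers relatively hyperbolic groups. Such elements are not available for a general acylindrically hyperbolic group (see the discussion in \cite{dy1}). In that generality, Hull and Osin \cite{ho} showed that the conjugacy growth is exponential, and a formal language version of the conjecture appears in \cite{ac}. More recently, Choi \cite{choi} showed that loxodromic WPD elements are generic in balls, and Ding and Yang \cite{dy2} showed that they are exponentially generic.

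Here we prove an asymptotic formula for $\Pi(n)$, with an exponentially small relative error, for every acylindrically hyperbolic group and every finite generating set (Theorem \ref{main}). As an application we obtain (\ref{order}) and the Strengthened Rivin Conjecture (Theorem \ref{rivinthm}).

The approach is taken from Colognese and Pollicott \cite{cp}. They count geodesics on a translation surface by breaking them at the singularities. This leads to paths made from a countable set of pieces which grows more slowly than the set of paths, and the generating function is then continued by means of a finite determinant, following Hofbauer and Keller \cite{hk}. A Cayley graph has no singularities, but we shall find points on a typical geodesic which can play their role. We also need a way of counting each conjugacy class exactly once, and for this we introduce a weight on its shortest elements.

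\section{Acylindrically hyperbolic groups}

This section fixes the setting and states the main result.

\begin{definition}
An isometric action is {\it acylindrical} if for each $\kappa$ there are $\Lambda$ and $N$ such that, for any two points at distance at least $\Lambda$, at most $N$ group elements move both by at most $\kappa$. A group is {\it acylindrically hyperbolic} if it has a non-elementary acylindrical action on a Gromov hyperbolic geodesic space.
\end{definition}

Examples include non-elementary relatively hyperbolic groups, mapping class groups of closed surfaces of genus at least two, and $\mathrm{Out}(F_k)$ for $k\ge2$ \cite{osin}. From now on $G$ is acylindrically hyperbolic. Then $h>0$, and $s_{m+n}\le s_ms_n$ gives $s_n\ge e^{hn}$.

By a theorem of Balasubramanya \cite{bal}, $G$ has a generating set, usually infinite, whose Cayley graph $X$ is quasi-isometric to a tree and on which the action is acylindrical and non-elementary. Adding $S$ to this set changes the metric by a bounded factor, so we may assume that it contains $S$. Thus $d_X\le d$. We write $\|g\|=d_X(1,g)$ and
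$$(y|y')_x=\tfrac12\big(d_X(x,y)+d_X(x,y')-d_X(y,y')\big).$$

\noindent
{\bf Properties of $X$.} We shall use the following three facts.
\begin{enumerate}
\item[(X1)] There is an integer $\Delta\ge1$ such that, for all $x,y,y'\in G$, every edge path in $X$ from $y$ to $y'$ has a vertex at $d_X$-distance at most $(y|y')_x+\Delta$ from $x$.
\item[(X2)] For each $\kappa$ there is an integer $\Lambda(\kappa)\ge1$ such that, if $d_X(x,y)\ge\Lambda(\kappa)$ and $x',y'\in G$, then the number of $f\in G$ with $d_X(fx,x')\le\kappa$ and $d_X(fy,y')\le\kappa$ is bounded in terms of $\kappa$.
\item[(X3)] There is $\kappa_0$ for which one can find $w_1,w_2,w_3\in G$, with all $\|w_i\|$ arbitrarily large, such that $(w_i|w_j)_1\le\kappa_0$ and $(w_i^{-1}|w_j^{-1})_1\le\kappa_0$ for $i\ne j$.
\end{enumerate}
Property (X1) combines hyperbolicity with the bottleneck property of quasi-trees: a path passes uniformly close to every point of a geodesic with the same ends (see \cite[Section 2]{bal}). Property (X2) is acylindricity with constant $2\kappa$. For (X3) one takes powers of three independent loxodromic elements \cite[Theorem 1.1]{osin}.

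Every point of an $X$-geodesic from $y$ to $y'$ is at distance at least $(y|y')_x$ from $x$. Hence (X1) implies
\begin{equation}\label{four}
(y|y'')_x\ge\min\{(y|y')_x,(y'|y'')_x\}-\Delta.
\end{equation}
It also implies the following.
\begin{enumerate}
\item[(X1$'$)] If the function $d_X(x,\cdot)$ is at least $s$ along an edge path and equals $s$ at both ends, then the ends are at $d_X$-distance at most $2\Delta$.
\end{enumerate}

We can now state the asymptotic formula.

\begin{thm}\label{main}
Let $G$ be an acylindrically hyperbolic group and let $S$ be any finite symmetric generating set. There are $\epsilon>0$, rational numbers $0=\delta_0<\dots<\delta_k$ and periodic functions $D_0,\dots,D_k:\mathbb Z\to[0,\infty)$, with $D_0$ not identically zero, such that
$$\Pi(n)=e^{hn}\sum_{j=0}^k\frac{D_j(n)}{n-\delta_j}+O\big(e^{(h-\epsilon)n}\big)\qquad\hbox{as }n\to\infty.$$
Moreover, only $O(e^{(h-\epsilon)n})$ classes of length $n$ fail to be primitive.
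\end{thm}

Sections 3 and 4 produce the substitutes for singularities, and Section 5 uses them to build a graph with finitely many vertices and countably many edges. Its paths are counted in Section 6. The weights are defined in Section 7 and summed in Section 8.

\begin{rem}
Neither the periodicity nor the shifts $\delta_j$ can be removed. The group $\mathbb Z/2*\mathbb Z/3$, generated by the non-trivial elements of its factors, has no classes of odd length $n>1$. For $F_2\times\mathbb Z/2$ with its standard generators, $\Pi(n)=3^n/n+3^{n-1}/(n-1)+O(3^{n/2})$.
\end{rem}

\section{Geodesic words}

Unless $X$ is mentioned, paths, geodesics and distances refer to $d$, and $B(r)$ is the ball of radius $r$ about $1$. Paths are parametrised by intervals of integers, and $|\gamma|$ is the number of steps of $\gamma$. Put $\Lambda=\Lambda(2\Delta)$. The first lemma is a form of an observation of Sisto \cite{sisto} (see also \cite{choi}).

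\begin{lemma}\label{short}
For each $T$ there is an integer $R(T)$ with the following property. If $d_X(x,x')\le2\Delta$, $d_X(y,y')\le2\Delta$, $d_X(x,y)\ge\Lambda$, $d(x,y)\le T$ and $d(x',y')\le T$, then $d(x,x')\le R(T)$.
\end{lemma}

\begin{proof}
There are finitely many possibilities for $a=x^{-1}y$ and $a'=x'^{-1}y'$. The element $x'^{-1}x$ takes $1$ and $a$ to within $2\Delta$ of $1$ and $a'$ in $X$. By (X2) it lies in a finite set depending only on $T$.
\end{proof}

\begin{lemma}\label{two}
For each $\eta>0$ there is an integer $R_\eta$ with the following property. Let $\gamma$ be a path from $x$ to $y$ and $\gamma'$ a path from $x'$ to $y'$, and let $\kappa$ be an integer with $d_X(x,x')\le\kappa$ and $d_X(y,y')\le\kappa$. If
$$d_X(x,y)\ge\eta(|\gamma|+|\gamma'|)+2\kappa+\Lambda,$$
then $\gamma$ passes within distance $R_\eta$ of $\gamma'$.
\end{lemma}

\begin{proof}
Let $\rho=d_X(x,\cdot)$ and $m=\lfloor(\rho(y)-2\kappa)/\Lambda\rfloor$, so that $m>\eta(|\gamma|+|\gamma'|)/\Lambda$. For $0\le j\le m$ let $x_j$ and $x_j'$ be the last points of $\gamma$ and $\gamma'$ at which $\rho=\kappa+j\Lambda$. On each path these occur in order. Go from $x_j$ along $\gamma$ to $y$, then along an $X$-geodesic to $y'$, and back along $\gamma'$ to $x'_j$. We have $\rho\ge\kappa+j\Lambda$ throughout, so $d_X(x_j,x_j')\le2\Delta$ by (X1$'$). For some $j<m$ the subpaths from $x_j$ to $x_{j+1}$ and from $x_j'$ to $x'_{j+1}$ have total length at most $\Lambda/\eta$. By Lemma \ref{short} we can take $R_\eta=R(\Lambda/\eta)$.
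\end{proof}

Next we show that a geodesic loses little of the progress that it makes in $X$.

\begin{lemma}\label{back}
For each $\eta>0$ there is $C_\eta$ such that, for every geodesic $\gamma:[0,n]\to G$ and all $0=t_0\le\dots\le t_m=n$,
$$d_X(\gamma(0),\gamma(n))\ge\sum_{i=1}^md_X(\gamma(t_{i-1}),\gamma(t_i))-\eta n-C_\eta m.$$
\end{lemma}

\begin{proof}
Let $\rho(t)=d_X(\gamma(0),\gamma(t))$ and $r_i=\rho(t_i)$, and let $v_i$ be the minimum of $\rho$ on $[t_{i-1},t_i]$. By (X1) the $i$th summand is at most $r_{i-1}+r_i-2v_i+2\Delta$. The sum is therefore at most
$$r_m+2\sum_i(r_{i-1}-v_i)+2\Delta m.$$
Call $(i,s)$ a {\it descent} if $s\in\Lambda\mathbb Z$ and $v_i\le s\le r_{i-1}-\Lambda$. For each $i$ there are at least $(r_{i-1}-v_i)/\Lambda-2$ descents. It thus suffices to show that, for $T=4\Lambda/\eta$, there are at most $m+2n/T+mR(T)$ descents in all.

Given a descent, let $j<i$ be the largest index with $v_j<s+\Lambda$, which exists since $v_1=0$. Then $\rho\ge s+\Lambda$ on $[t_j,t_{i-1}]$, and the pair $(j,s)$ determines $i$. If $v_j>s$ then $j$ determines $s$, so there are at most $m$ such descents.

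Otherwise, let $a<a'$ be the last times in $[t_{j-1},t_j]$ at which $\rho$ equals $s$ and $s+\Lambda$. Let $b'<b$ be the first times in $[t_{i-1},t_i]$ at which $\rho$ equals $s+\Lambda$ and $s$. By (X1$'$), both $d_X(\gamma(a),\gamma(b))$ and $d_X(\gamma(a'),\gamma(b'))$ are at most $2\Delta$. The open intervals $(a,a')$ belonging to different descents are disjoint, and so are the intervals $(b',b)$. Hence at most $2n/T$ descents have $a'-a>T$ or $b-b'>T$. For the others, Lemma \ref{short} gives $b-a=d(\gamma(a),\gamma(b))\le R(T)$. Then $t_{i-1}<b\le t_{i-1}+R(T)$. Since $b$ determines $s$, this leaves at most $R(T)$ descents for each $i$.
\end{proof}

We also need two preliminary counting estimates. The gluing in the proof is modelled on the extension lemma of Yang \cite{yang}, and the passage from a generating function to its coefficients follows Hutchcroft \cite{hutch}.

\begin{lemma}\label{count}
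\begin{enumerate}
\item[(a)] There is $C_0\ge1$ such that $s_n\le C_0e^{hn}$ for all $n$.
\item[(b)] For each $\xi>0$ there is $0<c<1/16$ such that, for arbitrarily large $N$, at most $\xi e^{hN}$ elements $g$ of length $N$ have $\|g\|<16cN$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\kappa=\kappa_0+\Delta$ and take $w_1,w_2,w_3$ from (X3) with $\|w_i\|>2\kappa+\Delta+\Lambda(4\kappa+4\Delta)$. By (\ref{four}), for any $y$ at most one $i$ has $(y|w_i)_1>\kappa$, and at most one has $(y|w_i^{-1})_1>\kappa$. So for each pair $g,g'$ we can choose $w$ among the three with $(g^{-1}|w)_1\le\kappa$ and $(g'|w^{-1})_1\le\kappa$. Put $x=gwg'$.

We have $(1|gw)_g\le\kappa$ and $(gw|x)_g=\|w\|-(g|x)_{gw}>\kappa+\Delta$. Thus (\ref{four}) gives $(1|x)_g\le\kappa+\Delta$, and symmetrically $(1|x)_{gw}\le\kappa+\Delta$. Fix for each $x$ an $X$-geodesic $\sigma_x$ from $1$ to $x$, which rests at $x$ after time $\|x\|$. By (X1) it passes within $\kappa+2\Delta$ of $g$ and of $gw$ in $X$. Hence $\|g\|\le|x|+\kappa+2\Delta$, and $g$ and $gw$ lie within $4\kappa+4\Delta$ of $\sigma_x(\|g\|)$ and $\sigma_x(\|g\|+\|w\|)$ in $X$. By (X2), the fibres of the map
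\begin{equation}\label{glue}
(g,g')\longmapsto(x,\|g\|)
\end{equation}
have bounded size. Also $|x|\le|g|+|g'|+O(1)$.

(a) Let $\Phi(t)=\sum_ns_nt^{n+1}$ for $e^{-h}/2\le t<e^{-h}$. By (\ref{glue}),
$$\Phi(t)^2\le C\sum_x(|x|+1)t^{|x|}=C\Phi'(t).$$
Integrating $(-1/\Phi)'\ge1/C$ from $t$ to $e^{-h}$ gives $\Phi(t)\le C/(e^{-h}-t)$. By submultiplicativity and the Cauchy--Schwarz inequality,
$$(n+1)\sqrt{s_nt^n}\le\sum_{j=0}^n\sqrt{s_jt^j}\sqrt{s_{n-j}t^{n-j}}\le\Phi(t)/t.$$
Now take $t=e^{-h}n/(n+1)$.

(b) Let $a_i$ be the number of $g$ with $|g|=i$ and $\|g\|<16ci$. Apply (\ref{glue}) to these $g$, with $n\le i<2n$, and to all $g'$ of length $2n-i$. Using (a) and $s_{2n-i}\ge e^{h(2n-i)}$, we get
$$\sum_{n\le i<2n}a_ie^{-hi}\le C'(cn+1),$$
with $C'$ independent of $c$ and $n$. For $n\ge1/c$ some term is at most $2C'c$, which is less than $\xi$ if $c$ is small.
\end{proof}

\section{Cuts and gates}

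For a word $w$ in $S$ we write $|w|$ for its number of letters and $\bar w$ for the element it represents. Order $S$, and order words first by length and then lexicographically. Let $\nf(g)$ be the least word representing $g$, and let $\mathcal L=\{\nf(g):g\in G\}$. Words in $\mathcal L$ are geodesic, and their subwords are again in $\mathcal L$.

Fix $c$ and $N$ from Lemma \ref{count}(b) with $\xi=(8C_0)^{-8}$ and $N\ge2C_c/c$, where $C_c$ is the constant of Lemma \ref{back} for $\eta=c$. A word $w$ of length $N$ is {\it active} if $\|\bar w\|\ge16cN$. The next definition is adapted from the bridges used by Kesten for self-avoiding walks \cite{kesten}.

\begin{definition}
Divide $w\in\mathcal L$, from the left, into $m=\lfloor|w|/N\rfloor$ blocks of length $N$ and a remainder. For $0\le j\le m$ let $Y_j$ be the number of active blocks minus the number of inactive blocks among the first $j$. The time $jN$ is a {\it cut} of $w$ if
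$$Y_i\le Y_j\le Y_{i'}\quad\hbox{whenever }0\le i\le j\le i'\le m.$$
We call $w$ a {\it head} if $|w|$ is a cut, a {\it tail} if $0$ is a cut, and a {\it bridge} if it is both. A non-empty bridge with no other cuts is {\it irreducible}.
\end{definition}

Splitting a word of $\mathcal L$ at two cuts gives a head, a bridge and a tail. Conversely, if $u$ is a head, $v$ a bridge, $u'$ a tail and $uvu'\in\mathcal L$, then the cuts of $uvu'$ are exactly those of its three factors. In particular, every bridge is uniquely a product of irreducible bridges.

The following estimate is in the spirit of the growth gap of Ding and Yang \cite{dy2}.

\begin{lemma}\label{gap}
There are $C,\epsilon_1>0$ such that, for every interval $J\subset[0,n]$ of length $r$, at most $Ce^{hn-\epsilon_1r}$ words in $\mathcal L$ of length $n$ have no cut in $J$.
\end{lemma}

\begin{proof}
We may assume $r\ge N$. For such a word, each $j$ with $jN\in J$ is an end of an interval of integers $[i,i']$ with $Y_{i'}<Y_i$. Choose one for each $j$. Their union $I$ consists of $b+1$ consecutive integers, where $b\ge r/N-2$. A minimal subcover of $I$ splits into two families of disjoint intervals, one of which covers at least half of $I$. This family spans at least $b/4$ blocks, and at least half of those are inactive. So at least $b/8$ of the $b$ blocks spanned by $I$ are inactive.

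Given $b$, there are at most $b+1$ choices for $I$ and $2^b$ choices for the positions of the inactive blocks. By Lemma \ref{count} the number of words is at most
$$\sum_{b\ge r/N-2}(b+1)\,C_0^2e^{hn}\big(2C_0\xi^{1/8}\big)^b,$$
and $2C_0\xi^{1/8}=1/4$.
\end{proof}

We turn to the geometric meaning of cuts. A geodesic word is {\it forward rich} if each of its prefixes, of length $t$ say, contains at least $t/(4N)-1$ disjoint active subwords. It is {\it backward rich} if the same holds for its suffixes. Tails are forward rich and heads are backward rich, in both cases with the better bound $t/(2N)-1/2$. By Lemma \ref{back}, such a prefix or suffix $w$ of length $t$ satisfies
\begin{equation}\label{progress}
\|\bar w\|\ge16cN\Big(\frac t{4N}-1\Big)-ct-C_c\Big(\frac{2t}N+1\Big)\ge2ct-2N.
\end{equation}
Fix an integer $M>(3N+\Delta)/c$, put $\mu=M+\Delta$, and fix an integer $L\ge(2N+2\mu+2\Delta)/c$.

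\begin{definition}
A time $t$ is a {\it gate} of a path $\gamma$ if
$$d_X(\gamma(s),\gamma(s'))\ge c(s'-s-2L)$$
for all $s\le t\le s'$ in the domain of $\gamma$.
\end{definition}

\begin{lemma}\label{junction}
Let a finite or infinite path $\gamma$ be divided into geodesic pieces by junction times, any two of which differ by at least $L$. Suppose that at each junction the preceding piece is backward rich, the following piece is forward rich, and $\gamma$ is geodesic on the times within $M$ of the junction. Then every junction is a gate.
\end{lemma}

\begin{proof}
Consider one junction, which we take to be $0$, with $\gamma(0)=1$. Let $s\le0\le s'$ lie in the two adjacent pieces. We claim that $(\gamma(s)|\gamma(s'))_1\le\mu$. This is clear if $|s|<M$ or $s'<M$. Otherwise, Lemma \ref{back} with $m=2$ gives
$$(\gamma(-M)|\gamma(M))_1+\Delta\le cM+C_c+\Delta<2cM-2N.$$
Travel from $\gamma(-M)$ back along $\gamma$ to $\gamma(s)$, then along an $X$-geodesic to $\gamma(s')$, and back along $\gamma$ to $\gamma(M)$. By (X1) we meet a point $y$ with $\|y\|<2cM-2N$. By (\ref{progress}) it lies on the $X$-geodesic, which proves the claim.

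Now let $[s,s']$ contain $k\ge1$ junctions, with images $x_1,\dots,x_k$, and put $x_0=\gamma(s)$ and $x_{k+1}=\gamma(s')$. We show by induction that $(x_0|x_{i+1})_{x_i}\le\mu+\Delta$. The case $i=1$ follows from the claim. For $i\ge2$ we have
$$(x_0|x_{i-1})_{x_i}=d_X(x_{i-1},x_i)-(x_0|x_i)_{x_{i-1}}\ge2cL-2N-\mu-\Delta>\mu+\Delta,$$
whereas $(x_{i-1}|x_{i+1})_{x_i}\le\mu$. So (\ref{four}) completes the induction. Hence
$$d_X(x_0,x_{k+1})\ge\sum_{i=0}^kd_X(x_i,x_{i+1})-2k(\mu+\Delta)\ge2c(s'-s)-(k+1)cL.$$
Finally, $(k-1)L\le s'-s$.
\end{proof}

Geodesics are forced to pass close to gates. It is in this sense that gates replace singularities.

\begin{lemma}\label{gate}
For each $k\ge0$ there is an integer $K(k)\ge k$ with the following property. Let $t$ be a gate of $\gamma$, let $s\le t\le s'$, and suppose that
$$d(x,\gamma(s))\le k+c(t-s)/4,\qquad d(y,\gamma(s'))\le k+c(s'-t)/4.$$
Then every geodesic from $x$ to $y$ passes within $K(k)$ of $\gamma(t)$.
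\end{lemma}

\begin{proof}
Take $t=0$. Extend $\gamma|_{[s,s']}$ by geodesics at both ends to a path $\alpha$ from $x$ to $y$. By the triangle inequality, for $p\le0\le q$,
$$d_X(\alpha(p),\alpha(q))\ge\tfrac c2(q-p)-C,\qquad\hbox{where }C=2cL+4k.$$
Let $\alpha'$ be a geodesic from $x$ to $y$ and put $R=R_{c/8}$. Let $p\le0\le q$ be the times nearest to $0$ at which $\alpha$ is within $R$ of $\alpha'$. We may assume $p<0<q$. The path $\alpha|_{[p+1,q-1]}$ does not come within $R$ of $\alpha'$. Its ends are within $R+1$ of the ends of a subpath of $\alpha'$, or of its reverse, of length at most $q-p+2R$. So the inequality in Lemma \ref{two} must fail, and
$$\tfrac c2(q-p-2)-C<\tfrac c4(q-p+R)+2R+2+\Lambda.$$
This bounds $q-p$ in terms of $k$, and $\alpha'$ passes within $q+R$ of $\alpha(0)$.
\end{proof}

For the rest of the note we put $K=K(R_{c/4})$, and we may assume $K\ge1$.

\section{An infinite graph}

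Whether a bridge can follow a given word depends on the whole of that word. We now show that only a finite amount of information is involved. The information is of the kind which Cannon used to describe cone types in hyperbolic groups \cite{cannon}.

\begin{definition}
The {\it signature} $\sig_k(w)$ of a word $w$ consists of its first $L$ and last $L$ letters (the whole word if $|w|<L$), together with the following two entries for each pair $b,b'\in B(k)$:
\begin{enumerate}
\item[(i)] the integer $|b\bar wb'|-|w|$;
\item[(ii)] $-1$, $0$ or $1$, according as $\nf(b\bar wb')$ is less than, equal to or greater than $w$.
\end{enumerate}
\end{definition}

The function $\sig_k$ takes finitely many values on $\mathcal L$, and $\sig_0(w)$ records whether $w\in\mathcal L$.

\begin{lemma}\label{subst}
For each $k$ there is $k'$ with the following property. Let $u$ be a head, $u'$ a tail, and $v_1,v_2$ bridges with $\sig_{k'}(v_1)=\sig_{k'}(v_2)$. If $uv_1u'\in\mathcal L$, then $\sig_k(uv_1u')=\sig_k(uv_2u')$. In particular, $uv_2u'\in\mathcal L$.
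\end{lemma}

\begin{proof}
Put $w_i=uv_iu'$, $k_1=K(K(k))$ and $k'=k+2k_1$. We may assume that $|v_1|,|v_2|\ge L$, since otherwise $v_1=v_2$. The words $w_1$ and $w_2$ have the same first and last $L$ letters, and they agree within $M$ letters of each junction. By Lemma \ref{junction}, both junctions are gates of both words.

Let $b,b'\in B(k)$, and read $\omega=\nf(b\bar w_1b')$ as a geodesic from $b^{-1}$ to $\bar w_1b'$. Two applications of Lemma \ref{gate} show that it passes within $k_1$ of $\bar u$ and afterwards within $k_1$ of $\bar u\bar v_1$. So $\omega=\omega_1\omega_2\omega_3$, where
$$\bar\omega_1=b\bar ub_1^{-1},\qquad\omega_2=\nf(b_1\bar v_1b_2),\qquad\bar\omega_3=b_2^{-1}\bar u'b'$$
and $b_1,b_2\in B(k_1)$. The lengths of $\omega_1$ and $\omega_3$ differ from those of $u$ and $u'$ by at most $k+k_1$. If $|\omega|=|w_1|$, we move the two division points so that $|\omega_1|=|u|$ and $|\omega_3|=|u'|$. In either case $b_1,b_2\in B(k')$.

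The word $\omega'=\omega_1\nf(b_1\bar v_2b_2)\,\omega_3$ represents $b\bar w_2b'$. Since the signatures of $v_1$ and $v_2$ agree, we have $|\omega'|-|w_2|=|\omega|-|w_1|$, and $\omega'$ compares with $w_2$ as $\omega$ does with $w_1$. As $\nf(b\bar w_2b')$ is at most $\omega'$, the entries (i) and (ii) for $w_2$ are at most those for $w_1$. The same argument applies with $w_1$ and $w_2$ exchanged.
\end{proof}

Fix $k_0\ge8K$ which is at least the number $k'$ given by Lemma \ref{subst} for $k=0$. Call two bridges $v_1,v_2$ {\it equivalent} if, for every bridge $e$ (possibly empty), either neither of $v_1e$ and $v_2e$ lies in $\mathcal L$, or both do and $\sig_{k_0}(v_1e)=\sig_{k_0}(v_2e)$. By Lemma \ref{subst}, with $u$ empty, there are finitely many equivalence classes $[v]$. If $v_1$ and $v_2$ are equivalent and $v_1e\in\mathcal L$, then $v_1e$ and $v_2e$ are equivalent. Indeed, if $e'$ is a bridge and $v_iee'\in\mathcal L$, then $ee'$ is a bridge.

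\begin{definition}
The oriented graph $\mathcal G$ has the classes $[v]$ as its vertices. For each class $[v]$ and each irreducible bridge $e$ with $ve\in\mathcal L$, it has an edge of length $|e|$ from $[v]$ to $[ve]$, labelled by $e$.
\end{definition}

Reading labels gives a length preserving bijection between the paths from $[\emptyset]$ to $[v]$ and the bridges in the class $[v]$.

\begin{lemma}\label{hyp}
The graph $\mathcal G$ has the following properties:
\begin{enumerate}
\item[(H1)] there are $O(e^{(h-\epsilon_1)n})$ edges of length $n$;
\item[(H2)] there are $O(e^{hn})$ paths of length $n$; and
\item[(H3)] the sum of $e^{-h|p|}$ over all paths $p$ diverges, where $|p|$ is the length of $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lemma \ref{gap} with $J=[1,n-1]$ gives (H1). Every vertex can be reached from $[\emptyset]$, so (H2) follows from Lemma \ref{count}(a). By Lemma \ref{gap}, if $r$ is a large constant and $n>2r$, then at least $e^{hn}/2$ words in $\mathcal L$ of length $n$ have cuts within $r$ of both ends. So the number of bridges with length in $[n-2r,n]$ is at least a constant multiple of $e^{hn}$, which gives (H3).
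\end{proof}

\section{Complex functions}

We count paths in $\mathcal G$ by the method of \cite[Sections 3 and 4]{cp}. Our graph need not be strongly connected, and its lengths are integers, so several poles can lie on the boundary of convergence. Let $N_{ab}(n)$ be the number of paths of length $n$ from a vertex $a$ to a vertex $b$.

\begin{definition}
Let $W(z)$ be the finite matrix whose $(a,b)$ entry is the sum of $(ze^{-h})^m$ over the edges from $a$ to $b$, where $m$ is the length of the edge. Let
$$\eta_{ab}(z)=\sum_{n\ge0}N_{ab}(n)e^{-hn}z^n.$$
\end{definition}

\begin{prop}\label{paths}
There are $\epsilon_2>0$, an integer $q\ge1$ and functions $P_{ab}$ of period $q$ such that
$$N_{ab}(n)=P_{ab}(n)e^{hn}+O(e^{(h-\epsilon_2)n}).$$
For some vertex $a$ the function $P_{aa}$ is not identically zero.
\end{prop}

\begin{proof}
By (H1), $W(z)$ is holomorphic in a disc of radius greater than $1$. By (H2), for $|z|<1$ we have
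$$\big(\eta_{ab}(z)\big)_{a,b}=\sum_{j\ge0}W(z)^j=(I-W(z))^{-1}.$$
Thus $\eta_{ab}$ extends meromorphically to the larger disc, with poles only where $\det(I-W(z))=0$. Since (H2) gives $\eta_{ab}(z)=O(1/(1-|z|))$ for $|z|<1$, the poles on the unit circle are simple.

Let $\zeta$ be such a pole. The strongly connected components of $\mathcal G$ put $W$ in block triangular form, so $W_0(\zeta)$ has eigenvalue $1$ for some irreducible diagonal block $W_0$. The entries of $W_0(\zeta)$ are bounded in modulus by those of $W_0(1)$. The spectral radius of $W_0(1)$ is at most $1$, because that of $W_0(t)$ is less than $1$ for $0<t<1$. By Wielandt's theorem \cite{gant}, $W_0(\zeta)=UW_0(1)U^{-1}$ for a diagonal unitary matrix $U$. Equality in the triangle inequality now forces $\zeta^m=U_{aa}/U_{bb}$ for each edge of this component from $a$ to $b$, of length $m$. Multiplying around a closed path shows that $\zeta$ is a root of unity. Subtracting the finitely many principal parts and applying Cauchy's estimate gives the formula.

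By (H3), the spectral radius of $W_0(1)$ equals $1$ for some irreducible block. For a vertex $a$ of this block we have $\sum_jW(1)^j(a,a)=\infty$, so $P_{aa}$ cannot vanish identically.
\end{proof}

\section{Weights on conjugacy classes}

Call $g$ {\it minimal} if $|g|=\ell(g)$. In a free group, a primitive class of length $n$ has exactly $n$ minimal elements. In general this number varies from class to class. We shall give the minimal elements weights whose sum over a typical class is the stable length
$$\tau=\tau(g)=\lim_{j\to\infty}|g^j|/j.$$
Recall that $d(x,g^jx)\ge j\tau$ for all $x$ and all $j\ge1$.

For $g\ne1$ let $\gamma_g:\mathbb Z\to G$ be the path with $\gamma_g(0)=1$ which reads $\nf(g)$ periodically. We say that $g$ is {\it gated} if $|g|\ge100K/c$ and $\gamma_g$ has a gate. A conjugacy class is {\it gated} if it has a gated minimal element.

A gated element acts loxodromically on $X$. By \cite[Lemma 6.5 and Corollary 6.6]{dgo}, the group $E^+(g)$ of elements commuting with some positive power of $g$ is then virtually cyclic. Its centre is infinite, so its elements of finite order form a finite normal subgroup $T(g)$ with $E^+(g)/T(g)\cong\mathbb Z$. The element $g$ is primitive exactly when it generates this quotient.

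\begin{definition}
Let $g$ be conjugate to a gated element. An {\it axis} of $g$ is a path $\lambda:\mathbb Z\to G$ with $\lambda(s+\ell(g))=g\lambda(s)$. A {\it line} of $g$ is a geodesic $\sigma:\mathbb Z\to G$ with $\sigma(s+k\tau)=g^k\sigma(s)$ for some $k\ge1$ with $k\tau\in\mathbb N$. For $z$ on a line, put
$$\beta_z(y)=\liminf_{j\to\infty}\big(d(y,g^jz)-j\tau\big),\qquad y\in G.$$
Let $H(g)$ be the set of these functions modulo additive constants.
\end{definition}

The union of the axes is $\Min(g)=\{x:d(x,gx)=\ell(g)\}$. A point $z$ lies on a line exactly when $d(z,g^kz)=k\tau$ for some $k\ge1$. The functions $\beta_z$ are analogues of the Peierls barrier in Aubry--Mather theory \cite{mather}. They are finite and $1$-Lipschitz, with $\beta_z(z)=0$ and $\beta_z(gy)=\beta_z(y)-\tau$. The triangle inequality gives $\beta_z\le\beta_{z'}+\beta_z(z')$. Using this and its counterpart with $z$ and $z'$ exchanged, we see that
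\begin{equation}\label{equiv}
\beta_z-\beta_{z'}\hbox{ is constant if and only if }\beta_z(z')+\beta_{z'}(z)=0.
\end{equation}
Notice also that a $1$-Lipschitz function $\beta$ with $\beta(g^ky)=\beta(y)-k\tau$, for some $k\ge1$ and all $y$, decreases at unit speed along every line. For such a function, and points $y,y'$ within $K$ of the same line,
\begin{equation}\label{near}
d(y,y')\le|\beta(y)-\beta(y')|+4K.
\end{equation}

\begin{lemma}\label{axes}
Let $g$ be gated and let $t$ be a gate of $\gamma_g$. Put $x=\gamma_g(t)$, $A=xB(K)$ and $Q=(\#B(K))!$.
\begin{enumerate}
\item[(a)] Every axis and every line of $g$ meets $A$.
\item[(b)] There exists a line of $g$. Moreover, $Q\tau\in\mathbb Z$ and $\ell(g)-2K\le\tau\le\ell(g)$.
\item[(c)] Every element of $H(g)$ is represented by some $\beta_z$ with $z\in A$.
\item[(d)] Let $f\in E^+(g)$ satisfy $f^m=g^k$, where $m\ge1$. Then $fx$ is within $K$ of every line, and $|\beta(fx)-\beta(x)+k\tau/m|\le4K$ for all $\beta\in H(g)$. In particular, $x^{-1}T(g)x\subset B(8K)$.
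\end{enumerate}
\end{lemma}

\begin{proof}
Write $n=|g|$ and $\gamma=\gamma_g$. All the times $t+jn$ are gates.

(a) Let $\lambda$ be an axis. For large $j$, Lemma \ref{two} applies to $\gamma|_{[t,t+jn]}$ and $\lambda|_{[0,j\ell(g)]}$, with $\eta=c/4$ and $\kappa=d_X(x,\lambda(0))$. So $d(\gamma(s),\lambda(s'))\le R_{c/4}$ for some $s$ and $s'$. After applying a power of $g$ we have $s\le t\le s+n$. The subpath of $\lambda$ from $\lambda(s')$ to $g\lambda(s')$ is a geodesic, and it meets $A$ by Lemma \ref{gate}.

If $\sigma$ is a line, invariant under $g^k$, we apply Lemma \ref{gate} to its segment from $g^{-jk}\sigma(0)$ to $g^{jk}\sigma(0)$ with $j$ large. The ends of this segment are at the fixed distance $d(\sigma(0),x)$ from $\gamma(t-jkn)$ and $\gamma(t+jkn)$.

(b) Since $K\le cn/4$, repeated use of Lemma \ref{gate} shows that a geodesic from $x$ to $g^jx$ visits $gA,g^2A,\dots,g^{j-1}A$ in this order. Consider the complete oriented graph on $A$, with loops, in which the edge from $y$ to $y'$ costs $d(y,gy')$. Then $d(x,g^jx)$ is the cost of a closed walk with $j$ edges. Hence $\tau\ge\tau_0$, where $\tau_0$ is the least mean cost of a simple cycle. If a cycle attaining $\tau_0$ has $k$ edges and passes through $z$, then $k\tau\le d(z,g^kz)\le k\tau_0$. So $\tau=\tau_0$ and $z$ lies on a line. Finally, $k\le\#B(K)$ and every edge costs at least $d(x,gx)-2K\ge\ell(g)-2K$.

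(c) If $z$ and $z'$ lie on the same line, then $\beta_z$ and $\beta_{z'}$ both decrease at unit speed along it, so $\beta_z(z')+\beta_{z'}(z)=0$. Now use (a) and (\ref{equiv}).

(d) Let $\sigma$ be a line. Each $f^{-i}\sigma$ is a line too, so $f^ix$ is within $K$ of $\sigma$ by (a). Both $\beta\circ f$ and $\beta$ decrease at unit speed along $\sigma$, so $\beta\circ f-\beta$ has a constant value $\theta$ there. Therefore
$$|\beta(f^{i+1}x)-\beta(f^ix)-\theta|\le2K\quad\hbox{for all }i.$$
Averaging over $0\le i<m$ gives $|\theta+k\tau/m|\le2K$, and the case $i=0$ then gives the stated bound. For $f\in T(g)$ take $k=0$ and use (\ref{near}).
\end{proof}

\begin{lemma}\label{powers}
Consider the classes of length $n$ which have a minimal element $g$ such that $\gamma_g$ has gates $t_1,t_2$ with $n/8\le t_2-t_1\le n/4$. Only $O(n^3e^{7hn/8})$ of them fail to be primitive.
\end{lemma}

\begin{proof}
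Let $n$ be large. If $g$ is not primitive, then it is a $j$th power in $E^+(g)/T(g)$ for some $j\ge2$. So there is $f\in E^+(g)$ with $f^m=g^k$ and $k/m=\lfloor j/2\rfloor/j\in[1/3,1/2]$.

Put $x_i=\gamma_g(t_i)$ and take $\beta\in H(g)$. Along $n$ steps of $\gamma_g$ the function $\beta$ drops by $\tau\ge n-2K$, so $\beta(x_1)-\beta(x_2)$ lies between $n/8-2K$ and $n/4$. By Lemma \ref{axes}(d), the five points
$$x_1,\quad x_2,\quad fx_1,\quad fx_2,\quad gx_1$$
are within $K$ of a line, and $\beta$ decreases from each to the next. By (\ref{near}), the four successive distances sum to at most $n+16K$. Thus $x_1^{-1}gx_1=ab\,ab'$, where $a=x_1^{-1}x_2$ has length $t_2-t_1\ge n/8$ and $2|a|+|b|+|b'|\le n+16K$. It follows that $|a|+|b|+|b'|\le7n/8+16K$, and Lemma \ref{count}(a) bounds the number of triples.
\end{proof}

Let $g$ belong to a gated class and let $\beta\in H(g)$. For $s\in\mathbb R$ put
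$$m_\beta(s)=\#\{y\in\Min(g):\beta(y)\le s<\beta(y)+1\}.$$
This function has period $\tau$. It is at least $1$, since along an axis $\beta$ runs from $+\infty$ to $-\infty$ in steps of size at most $1$. It is finite, since $\Min(g)$ consists of finitely many $\langle g\rangle$-orbits by Lemma \ref{axes}(a). Let $Z(g)$ denote the centraliser of $g$.

\begin{definition}
The {\it weight} of a minimal element $g$ of a gated class is
$$F(g)=\frac{\#(T(g)\cap Z(g))}{\#H(g)}\sum_{\beta\in H(g)}\int_{\beta(1)}^{\beta(1)+1}\frac{ds}{m_\beta(s)}.$$
For all other $g\in G$ we put $F(g)=0$.
\end{definition}

The integrals do not depend on the additive constants. By Lemma \ref{axes}, $H(g)$ is finite and non-empty, and $0\le F\le\#B(8K)$.

\begin{lemma}\label{weights}
\begin{enumerate}
\item[(a)] The sum of $F$ over a gated class is at most $\tau$, with equality if the class is primitive.
\item[(b)] Let $g$ be minimal and gated, with a gate $t\ge0$, and let $\beta\in H(g)$. If $y\in\Min(g)$ and $|\beta(y)-\beta(1)|\le1$, then $|y|\le3t+7K+2$.
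\end{enumerate}
\end{lemma}

\begin{proof}
(a) Fix $g$ in the class. Its minimal conjugates are the elements $x^{-1}gx$ with $x\in\Min(g)$, and each arises from exactly $[Z(g):\langle g\rangle]$ orbits $\langle g\rangle x$. The weight of $x^{-1}gx$ is given by the formula for $F(g)$ with $\beta(x)$ in place of $\beta(1)$. For each $\beta$, periodicity gives
$$\sum_{x\in\langle g\rangle\backslash\Min(g)}\int_{\beta(x)}^{\beta(x)+1}\frac{ds}{m_\beta(s)}=\int_0^\tau\frac{m_\beta(s)}{m_\beta(s)}\,ds=\tau.$$
The total weight is therefore $\tau\,\#(T(g)\cap Z(g))/[Z(g):\langle g\rangle]$. Now $Z(g)$ contains $\langle g\rangle\times(T(g)\cap Z(g))$, and equals it when $g$ is primitive.

(b) Let $n=|g|$, let $\lambda$ be an axis with $\lambda(0)=y$, and choose $s$ with $\lambda(s)$ within $K$ of $\gamma_g(t)$. Along $n$ steps of $\lambda$ the function $\beta$ drops by $\tau\ge n-2K\ge n/2$. Along $j<n$ steps it therefore drops by at least $j-2K$. Since $|\lambda(s)|\le t+K$, we get
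$$|s|/2-2K\le|\beta(\lambda(s))-\beta(y)|\le t+K+1.$$
The claim follows from $|y|\le|s|+t+K$.
\end{proof}

\section{Proof of Theorem \ref{main}}

It remains to show that the weight of a typical element can be read from its two ends and a vertex of $\mathcal G$. Fix an integer $\Theta\ge28/c$, and let $r\ge\max\{L,100K/c\}$.

\begin{definition}
A word $w\in\mathcal L$ of length $n\ge4\Theta r$ is {\it $r$-regular} if it has a cut in each of the intervals
$$[r,2r],\qquad[\Theta r,\Theta r+r],\qquad[n-\Theta r-r,n-\Theta r],\qquad[n-r,n].$$
Let $t_0$ and $t_1$ be its first cuts in the first and second intervals, and let $t_2$ be its last cut in the third. The {\it standard factorisation} $w=uvu'$ is obtained by splitting at $t_1$ and $t_2$. We write $u_0$ for the prefix of length $t_0$.
\end{definition}

By the description of cuts in Section 4, there are finite sets $\mathcal U_r$ of heads and $\mathcal U_r'$ of tails, with lengths in $[\Theta r,\Theta r+r]$, which have the following property. For every $n\ge4\Theta r$, the standard factorisations of the $r$-regular words of length $n$ are exactly the products $uvu'\in\mathcal L$ of length $n$ in which $u\in\mathcal U_r$, $u'\in\mathcal U'_r$ and $v$ is a bridge.

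\begin{lemma}\label{regular}
Let $w$ be $r$-regular and suppose that $u'u_0$ is geodesic, as it is when $\bar w$ is minimal. Then $t_0$, $t_1$ and $t_2$ are gates of $\gamma_{\bar w}$.
\end{lemma}

\begin{proof}
We apply Lemma \ref{junction} with junctions at these times modulo $|w|$. Two of the three pieces in a period are bridges, so we need only check that the third, $u'u_0$, is rich in both directions. In any prefix of it, at least half of the letters form a prefix of the tail $u'$. In any suffix, discard the letters of $u'$ after its last cut. There are at most $r\le|u_0|$ of these, so at least half of the letters remain, and they form at most two suffixes of heads. The bound $t/(2N)-1/2$ for heads and tails now gives the bound $t/(4N)-1$.
\end{proof}

\begin{lemma}\label{transfer}
Let $uv_1u'$ and $uv_2u'$ be standard factorisations of $r$-regular words, representing $g_1$ and $g_2$, and suppose that $[v_1]=[v_2]$. Then $F(g_1)=F(g_2)$. If this weight is non-zero, then $|g_1|-\tau(g_1)=|g_2|-\tau(g_2)$.
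\end{lemma}

\begin{proof}
We may assume that one of the elements, say $g_1$, is minimal. Then $u'u_0$ is geodesic, so Lemma \ref{regular} applies to both words.

Let $x,y\in B(7r)$ and $j\ge1$. We have $7r\le c\Theta r/4$ and $K\le cr/4$. So Lemma \ref{gate} shows that a geodesic from $x$ to $g_i^jy$ passes, in order, within $K$ of the $2j$ points at which the copies of $v_i$ in $(uv_iu')^j$ begin and end. Hence $d(x,g_i^jy)$ is the minimum over $b_1,\dots,b_{2j}\in B(K)$ of
$$|x^{-1}\bar ub_1|+\sum_{m=1}^j|b_{2m-1}^{-1}\bar v_ib_{2m}|+\sum_{m=1}^{j-1}|b_{2m}^{-1}\bar u'\bar ub_{2m+1}|+|b_{2j}^{-1}\bar u'y|.$$
Since $\sig_{k_0}(v_1)=\sig_{k_0}(v_2)$, we obtain
\begin{equation}\label{same}
d(x,g_1^jy)-j|g_1|=d(x,g_2^jy)-j|g_2|\qquad(x,y\in B(7r),\ j\ge1).
\end{equation}
Dividing by $j$ and letting $j\to\infty$ gives $|g_1|-\tau(g_1)=|g_2|-\tau(g_2)$.

Now apply Lemma \ref{axes} at the gate $t_0$. The set $A=\bar u_0B(K)$ is the same for both elements and lies in $B(7r)$. By part (a), $\ell(g_i)=\min_{x\in A}d(x,g_ix)$, so (\ref{same}) shows that $g_2$ is also minimal. It further shows that the following are the same for $i=1$ and $i=2$: the set $\Min(g_i)\cap B(7r)$; the set of $z\in A$ which lie on a line; and the restrictions of the corresponding functions $\beta_z$ to $B(7r)$. By Lemma \ref{axes}(c) and (\ref{equiv}), this gives a bijection between $H(g_1)$ and $H(g_2)$. By Lemma \ref{weights}(b), only points of $B(7r)$ contribute to the integrals defining $F(g_i)$. So corresponding integrals agree.

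Finally, let $f\in T(g_1)\cap Z(g_1)$. By Lemma \ref{axes}(d) at the gates $t_1$ and $t_2$, the elements
$$b=\bar u^{-1}f\bar u\quad\hbox{and}\quad b'=\bar v_1^{-1}b\,\bar v_1=\bar u'f\bar u'^{-1}$$
lie in $B(8K)$. The relation $b^{-1}\bar v_1b'=\bar v_1$ is recorded in entry (ii) of the signature, so $b^{-1}\bar v_2b'=\bar v_2$ as well. This says that $f$ commutes with $g_2$. By symmetry, $T(g_1)\cap Z(g_1)=T(g_2)\cap Z(g_2)$.
\end{proof}

Let $0=\delta_0<\dots<\delta_k$ be the elements of $Q^{-1}\mathbb Z\cap[0,2K]$. By Lemma \ref{axes}(b), $|g|-\tau(g)$ is one of these whenever $F(g)\ne0$. Put
$$\Sigma_j(n)=e^{-hn}\sum_{|g|=n,\ \tau(g)=n-\delta_j}F(g).$$

\begin{prop}\label{sums}
There are $\epsilon_3>0$ and non-negative functions $D_j$ of period $q$ such that $\Sigma_j(n)=D_j(n)+O(e^{-\epsilon_3n})$. The function $D_0$ is not identically zero.
\end{prop}

\begin{proof}
Let $n\ge4\Theta r$. Since $F$ is bounded, Lemma \ref{gap} shows that the elements for which $\nf(g)$ is not $r$-regular contribute $O(e^{-\epsilon_1r})$ to $\Sigma_j(n)$.

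Group the others by $u\in\mathcal U_r$, $u'\in\mathcal U_r'$ and the vertex $b=[v]$. By Lemma \ref{subst}, these data determine whether $uvu'\in\mathcal L$. By Lemma \ref{transfer}, they then determine the contribution of the word to $e^{hn}\Sigma_j(n)$, independently of $n\ge4\Theta r$. Call this contribution $F_j(u,b,u')$, and put it equal to zero if there is no such word. The regular words contribute
$$e^{-hn}\sum_{u,b,u'}F_j(u,b,u')\,N_{[\emptyset]b}(n-|u|-|u'|).$$
Here $n-|u|-|u'|\ge n/4$, and $\sum_{u,u'}e^{-h(|u|+|u'|)}=O(r^2)$ by Lemma \ref{count}(a). So Proposition \ref{paths} provides a function $D_{j,r}$ of period $q$ with
$$\Sigma_j(n)=D_{j,r}(n)+O\big(e^{-\epsilon_1r}+r^2e^{-\epsilon_2n/4}\big),$$
uniformly in $r$ and $n\ge4\Theta r$. Apply this to $n$ and to $n+q$ with the same $r=\lfloor n/(4\Theta)\rfloor$. We find that $\Sigma_j(n+q)-\Sigma_j(n)$ is exponentially small. Hence $\Sigma_j$ converges exponentially fast along each residue class modulo $q$, and we let $D_j$ be the limit.

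Now take the vertex $a$ from Proposition \ref{paths}. Distinct closed paths at $a$ of length $n$ are labelled by distinct bridges $w$, all of whose powers lie in $\mathcal L$. Thus $\tau(\bar w)=n$ and $\bar w$ is minimal. For large $n$, Lemma \ref{junction} shows that $0$ is a gate of $\gamma_{\bar w}$, so $F(\bar w)\ge1/\#B(7K+2)$ by Lemma \ref{weights}(b). Therefore $D_0\ge P_{aa}/\#B(7K+2)$.
\end{proof}

We can now finish the proof of Theorem \ref{main}. Let $n$ be large, put $r=\lfloor n/(5\Theta)\rfloor$, and choose a minimal element $g$ in each class of length $n$. By Lemma \ref{gap}, $\nf(g)$ is $r$-regular for all but $O(e^{hn-\epsilon_1r})$ classes. In the regular case, Lemma \ref{regular} gives gates $t_0,t_1$ with $n/8\le t_1-t_0\le n/4$, and Lemma \ref{powers} applies. So there is $0<\epsilon\le\epsilon_3$ such that all but $O(e^{(h-\epsilon)n})$ classes of length $n$ are gated and primitive.

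Let $\Pi_j(n)$ be the number of gated primitive classes of length $n$ with $\tau=n-\delta_j$. By Lemma \ref{weights}(a), each of them has total weight $n-\delta_j$, and every class of length $n$ has total weight at most $n$. Thus
$$e^{hn}\Sigma_j(n)=(n-\delta_j)\Pi_j(n)+O\big(ne^{(h-\epsilon)n}\big).$$
Divide by $n-\delta_j$, sum over $j$ and apply Proposition \ref{sums}. This proves the theorem. \qed

\section{Conjugacy growth series}

We now return to the conjecture of Antol\'in and Ciobanu.

\begin{thm}\label{rivinthm}
Let $G$ be an acylindrically hyperbolic group and let $S$ be any finite symmetric generating set. There is a strictly positive periodic function $C(n)$ such that
$$\phi_{cj}(n)\sim\phi_{pc}(n)\sim C(n)\frac{e^{hn}}n\qquad\hbox{as }n\to\infty,$$
and $\phi_{cm}$ satisfies (\ref{order}). The generating series of $\phi_{cj}$, $\phi_{pc}$ and $\phi_{cm}$ are transcendental over $\mathbb C(z)$.
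\end{thm}

\begin{proof}
Summing the formula of Theorem \ref{main} gives the two asymptotic relations, with
$$C(n)=\sum_{m\ge0}e^{-hm}\sum_{j=0}^kD_j(n-m).$$
This is positive because $D_0$ is periodic and not identically zero. By the end of Section 8, the gated primitive classes satisfy the same asymptotic formula.

Clearly $\phi_{cm}\le\phi_{cj}$. For the lower bound, let $g$ be gated and primitive, and let $g'$ be a primitive element commensurate with $g$. After conjugating $g'$ we have $g'^m=g^k$ with $m\ge1$ and $k\ne0$. Primitivity of both elements forces $m=|k|$. Since $g'\in E^+(g)$, it follows that $g'\in g^{\pm1}T(g)$. By Lemma \ref{axes}(d), a commensurability class therefore contains at most $2\,\#B(8K)$ gated primitive conjugacy classes. So all three functions satisfy (\ref{order}).

The last step is essentially that of \cite{ac}. By (\ref{order}), as $z$ increases to $e^{-h}$ the series $\sum_n\phi(n)z^n$ stays between two positive multiples of $\log(1/(e^{-h}-z))$. A non-zero algebraic function has a Puiseux expansion at $e^{-h}$, and so is asymptotic to a constant multiple of a rational power of $e^{-h}-z$. These two behaviours are incompatible.
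\end{proof}

\begin{rem}
We end with three comments.
\begin{enumerate}
\item An element is sometimes called primitive if it is not a proper power. Every primitive element in our sense has this property, so Theorems \ref{main} and \ref{rivinthm} hold with either convention.
\item Let $G$ be the mapping class group of a closed surface of genus at least two. A reducible element of infinite order has a power lying in a subgroup $\mathbb Z^2$, whereas $E^+(g)$ is virtually cyclic for gated $g$. So gated elements are pseudo-Anosov, and the formula of Theorem \ref{main} also counts the pseudo-Anosov conjugacy classes of word length $n$.
\item The argument gives no useful bound on $\epsilon$ or on the period, both of which depend on $S$. For commensurability classes we have found only the order of growth.
\end{enumerate}
\end{rem}

\end{document}
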